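# Dimension Selection for Arbitrary Distributions: Reweighted PCA and the Exact Phase Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Baik–Ben Arous–Péché (BBP) transition tells us which principal components can be detected in high dimensions, but it relies on strong assumptions about the noise. We determine the threshold for every distribution whose one-dimensional marginals have bounded moments of some order $q>4$. The covariance matrix and the dependence between coordinates are arbitrary and unknown, and the threshold is an explicit function of the second and fourth moments. Above it, a reweighted form of PCA consistently counts and estimates the population eigenvalues. The same procedure estimates the threshold itself. Below it, an extra component can be planted in any given distribution so that no test detects it consistently. The main tool is a sharp spectral bound for sums of independent rank-one matrices that requires no concentration of quadratic forms.

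## 1 Introduction

Every application of principal component analysis (PCA) requires a decision about how many components to keep. Suppose the dimension $p$ and the sample size $n$ satisfy $p/n\to\gamma$. For white noise with independent, light-tailed coordinates, a population eigenvalue is visible in the sample spectrum exactly when it exceeds $1+\sqrt\gamma$ [2, 3].

Chandak and Yun [10] recently proposed selecting the dimension from the agreement between two half-sample subspaces, in part to avoid a parametric noise model. Their simulations show considerable robustness to heavy tails. Their guarantees, however, assume white noise generated by independent entries with all moments finite, and hold only above $1+\sqrt{2\gamma}$.

Many ordinary data sets fall outside such models:

- **Varying scales.** For multivariate $t$ data, the largest sample eigenvalue diverges even when there is no signal.
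- **Heterogeneous populations.** For a mixture, the limiting sample spectrum is not determined by the population covariance.
- **Nonlinear features.** Coordinates computed from a common input can be uncorrelated and still strongly dependent.

Two questions arise.

1. Which components can be detected when nothing is known about the distribution beyond a moment bound?
2. Can one procedure find all of them without being told where the noise ends?

We answer both. Let $\Sigma_0$ be the covariance restricted to the complement of a fixed number of leading eigenvectors. The threshold is the level $\ell$ at which the kernel
$$
(x,x')\longmapsto \frac1n\big(x^\top(\ell-\Sigma_0)^{-1}x'\big)^2
$$
has operator norm one on $L^2$ of the data distribution.

### 1.1 Literature overview

The transition for a general covariance applied to independent entries is described in [2]. Selectors such as [14, 18] are calibrated by the corresponding Marchenko–Pastur law. Heavy-tailed and heteroscedastic entries have been treated by self-avoiding walks [12] and random splitting [5].

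Impossibility below the BBP threshold is known for Gaussian white noise and several other explicit models [17, 21, 22]. For a general covariance, Dobriban [13] identifies the best test among linear spectral statistics.

Under marginal moment assumptions alone, covariance estimation is understood up to constant factors [1, 25, 26]. Such bounds cannot locate a phase transition. The sharp upper edge $(1+\sqrt\gamma)^2$ of [27] was extended to dependent coordinates by Chafaï and Tikhomirov [9], under a tail condition on projections of every rank. The sharp matrix inequalities of [4, 7] need summands of small norm, whereas $xx^\top/n$ has norm of order one here. To our knowledge, no exact threshold was previously known under marginal moment assumptions.

Several of our ingredients have precedents.

- Downweighting observations appears in robust estimation [20] and heteroscedastic PCA [16]. Our weighted matrix is an analogue of the Bethe Hessian of a graph [23].
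- The spectral bound combines the barrier method [6, 9, 25] with the idea of following a resolvent along a path on which it is nearly a martingale [24].
- Estimating powers of a covariance matrix by products of independent factors follows [19].
- The lower bound resembles stochastic localization [15]. It uses evenness to apply a Poincaré inequality twice, in the spirit of [11].

### 1.2 Main contributions

Theorem 4.2 gives a polynomial-time estimator of $\max(\lambda_j,\ell_c)$, where $\lambda_j$ is the $j$th population eigenvalue and $\ell_c$ is the threshold. It is valid uniformly over the moment class. It yields a dimension selector that reaches $\ell_c$, and a subspace that is aligned with the signal.

Theorem 4.3 shows that $\ell_c$ cannot be improved at *any* distribution in the class. It holds even when the null distribution is completely known.

Both results rest on Theorem 3.1, a sharp bound for a reweighted sample covariance matrix. That theorem also gives the classical upper edge bound from a norm bound and marginal moments alone (Corollary 3.2).

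### 1.3 Outline

Section 2 introduces the fourth-moment operator, and Section 3 states the spectral bound. Section 4 presents the threshold, the procedure and the lower bound. Appendices A, B and C contain the proofs for these three sections.

## 2 Preliminaries

### 2.1 Notation

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius or Hilbert–Schmidt norm, and $\|\cdot\|_1$ for the trace norm. The symbol $\preceq$ denotes the semidefinite order. Eigenvalues are listed in decreasing order. The letters $e,e'$ denote deterministic unit vectors, and $x'$ is an independent copy of $x$. Constants $c,C>0$ may change between lines and depend only on the fixed parameters of each statement.

For $q>4$ and $L\ge1$, let $\mathcal P_n(q,L)$ be the set of laws of random vectors $x\in\mathbb R^p$ such that
$$
p\le Ln,\qquad \sup_e\|\langle x,e\rangle\|_{L^q}\le L .
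$$
Minkowski's inequality gives $\mathbb E\|x\|^q\le(L^2p)^{q/2}$. We put $\Sigma=\mathbb E xx^\top$, which is the covariance matrix for centered data. Its eigenpairs are $(\lambda_j,u_j)$, and $\mathcal U_{[d]}=\operatorname{span}(u_1,\dots,u_d)$.

### 2.2 The fourth-moment operator

**Definition 2.1.** For symmetric $B$, define
$$
\mathcal S_x(B)=\frac1n\,\mathbb E\big[(x^\top Bx)\,xx^\top\big],\qquad 
\rho(x)=\frac1n\sup_{\|B\|_F\le1}\mathbb E(x^\top Bx)^2 .
$$
For $G\succeq0$, put $\rho(x;G)=\rho(G^{1/2}x)$.

The map $\mathcal S_x$ preserves the semidefinite order. For the Frobenius inner product, it is self-adjoint and nonnegative with norm $\rho(x)$. Equivalently, $\rho(x;G)$ is the operator norm of the kernel $n^{-1}(x^\top Gx')^2$.

**Proposition 2.1.** Suppose $\sup_e\|\langle x,e\rangle\|_{L^4}\le L$, and write $\rho=\rho(x)$.

(a) $\|\mathcal S_x(B)\|\le L^2\sqrt{\rho/n}\,\|B\|_F$.

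(b) If $\rho>0$, there is $B\succeq0$ with $\|B\|_F=1$, $\mathcal S_x(B)=\rho B$ and $\|B\|\le L^2/\sqrt{\rho n}$. In particular, $\rho\le L^4p/n$.

(c) For every $m\ge1$, we have $L^{-4}\rho^{m+1}\le n^{-1}\operatorname{tr}\mathcal S_x^m(I)\le(p/n)\rho^m$.

(d) The map $G\mapsto\rho(x;G)$ is monotone and homogeneous of degree two, and
$$
|\rho(x;G)-\rho(x;G')|\le L^4n^{-1}(\|G\|+\|G'\|)\|G-G'\|_1 .
$$

## 3 Spectral Bounds under Arbitrary Dependence

Let $x_1,\dots,x_n$ be independent copies of $x$, and set
$$
H_k=I+\frac kn\Sigma-\sum_{i=1}^k\frac{x_ix_i^\top}{n+\|x_i\|^2},\qquad 0\le k\le n .
$$

**Theorem 3.1.** Fix $q>4$, $L,\tau\ge1$ and $\kappa\in(0,1)$. There are positive constants $a=a(q)$ and $C_0=C_0(L,\kappa)$, and constants $c,n_0>0$ depending on all four parameters, with the following property. Suppose $n\ge n_0$, the law of $x$ lies in $\mathcal P_n(q,L)$, $\|x\|^2\le\tau n$ almost surely, and $\rho(x)\le1-\kappa$. Then, for each $e$, with probability at least $1-n^{-a}$,
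$$
H_k\succeq cI\ \text{ for all }k\le n,\qquad |e^\top H_n^{-1}e-1|\le n^{-a},\qquad\|H_n^{-1}e\|\le C_0 .
$$

Classical arguments fix the resolvent and use the randomness of a new observation to show that a quadratic form concentrates. That step can fail under our assumptions. We instead fix the new observation and use the randomness of the resolvent. The weights are chosen so that the resolvent is nearly a martingale.

**Corollary 3.2 (Sharp upper edge).** Suppose the law of $x$ lies in $\mathcal P_n(q,L)$ and $\Sigma\preceq I$. If $\max_i\|x_i\|^2\le(\gamma+o_{\mathbb P}(1))n$ for a fixed $\gamma>0$, then
$$
\Big\|\frac1n\sum_{i=1}^nx_ix_i^\top\Big\|\le(1+\sqrt\gamma)^2+o_{\mathbb P}(1).
$$

Standard Gaussian vectors with $p/n\to\gamma$ attain this bound.

## 4 High-Dimensional Dimension Selection

We make the following assumptions.

- **(A1)** The observations are i.i.d. from an unknown law $P\in\mathcal P_n(q,L)$.
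- **(A2)** A reference dimension $D<p$ is fixed.

As in [10], $D$ is the largest dimension under consideration. We impose no spiked structure and no limiting spectral distribution.

### 4.1 Population benchmark

**Definition 4.1.** For $\ell>\lambda_{D+1}$, let $R_\ell=\sum_{j>D}u_ju_j^\top/(\ell-\lambda_j)$. The *detection threshold* of $P$ is
$$
\ell_c=\inf\{\ell>\lambda_{D+1}:\rho(x;R_\ell)\le1\}.
$$

Proposition 2.1 gives $\max(\lambda_1,\ell_c)\le\Lambda:=2L^3$. Since $\ell R_\ell$ is nonincreasing, so is $\ell^2\rho(x;R_\ell)$. Hence
$$
\rho(x;R_\ell)\le(\ell_c/\ell)^2\quad(\ell>\ell_c),\qquad \rho(x;R_\ell)\ge1\quad(\lambda_{D+1}<\ell\le\ell_c).\tag{1}
$$

In the following examples, $\|G\|=O(1)$. Each formula follows by separating the conditional mean of a quadratic form $x^\top Bx$ from its conditional variance, whose expectation is $O(\|B\|_F^2)$.

1. **Independent entries.** Let $x=\Sigma^{1/2}Z$, where $Z$ has independent standardized coordinates with bounded fourth moments. Then $\rho(x;G)=n^{-1}\operatorname{tr}(G\Sigma)^2+o(1)$. We recover the generalized BBP equation $n^{-1}\sum_{j>D}\lambda_j^2/(\ell-\lambda_j)^2=1$. In the model of [10], $\ell_c\to1+\sqrt\gamma$.

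2. **Scale mixtures.** Let $x=\xi\Sigma^{1/2}Z$, with $\xi$ independent of $Z$ and $\mathbb E\xi^2=1$. The preceding expression for $\rho$ is multiplied by $\mathbb E\xi^4$. For unit-variance multivariate $t_\nu$ noise with $\nu>4$, this gives $\ell_c\to1+\sqrt{\gamma(\nu-2)/(\nu-4)}$.

3. **Gaussian mixtures.** For $P=\sum_a\pi_a\mathcal N(0,C_a)$ with bounded $C_a$, $\rho(x;G)$ is within $o(1)$ of the largest eigenvalue of the matrix with entries $n^{-1}\sqrt{\pi_a\pi_b}\operatorname{tr}(GC_aGC_b)$.

### 4.2 Reweighted dimension selection

Theorem 3.1 suggests examining a level $\ell$ with the weights $(n+x_i^\top R_\ell x_i)^{-1}$. These involve the unknown covariance only through quadratic forms, which an arbitrarily small fixed fraction of the sample can estimate.

Call a random matrix $\hat B$ a *proxy* for a deterministic matrix $B$ if
$$
\|B\|\le C,\qquad\sup_{e,e'}\|e^\top(\hat B-B)e'\|_{L^{q/2}}\le Cn^{-1/2}.
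$$
A *block* is a set $J$ of at least $cn$ observations. For fixed $\varepsilon>0$, put $\tilde x=x\mathbf 1\{\|x\|^2\le n/\varepsilon\}$ and
$$
\hat{\mathcal S}_J(B)=\frac1{n|J|}\sum_{i\in J}(\tilde x_i^\top B\tilde x_i)\,\tilde x_i\tilde x_i^\top .
$$

**Proposition 4.1.** Under (A1), the following hold.

(a) The matrix $|J|^{-1}\sum_{i\in J}x_ix_i^\top$ is a proxy for $\Sigma$.

(b) Fixed linear combinations of proxies, and products of independent proxies, are proxies for the corresponding combinations and products.

(c) If $\hat B$ is a proxy for a symmetric $B$ and is independent of the block $J$, then $\hat{\mathcal S}_J(\hat B)$ is a proxy for $\mathcal S_{\tilde x}(B)$.

Thus finitely many disjoint blocks provide a proxy for any fixed polynomial in $\Sigma$.

**Algorithm 1 (Reweighted dimension selection).** The inputs are $D$, $L$, a resolution $\delta\in(0,1)$, and tuning constants $m,\eta,\varepsilon$. Put $\kappa=\delta/(8\Lambda)$.

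1. Keep the first $n'=\lceil(1-\varepsilon)n\rceil$ observations. Divide the rest into the fixed number of blocks needed below.
2. For each $\ell\in\{\delta,2\delta,\dots\}\cap[0,\Lambda]$, do the following.
   - Choose a polynomial $f_\ell$ within $\varepsilon$ of $g_\ell(t)=1/\max(\ell-t,\delta)$ on $[0,L^2]$. Build independent proxies $\hat G_0,\dots,\hat G_{2m}$ for $f_\ell(\Sigma)$.
   - Using fresh blocks $J_i$, compute $\hat B_0=\hat G_0$ and $\hat B_i=\hat G_{2i-1}\hat{\mathcal S}_{J_i}(\hat B_{i-1})\hat G_{2i}$. Declare $\ell$ *unstable* if $n^{-1}\operatorname{tr}\hat B_m>(1-4\kappa)^m$.
   - Form
   $$
   \hat M_\ell=\sum_{i\le n'}\frac{\tilde x_i\tilde x_i^\top}{n'+(\tilde x_i^\top\hat G_0\tilde x_i)_+}.
   $$
3. For $j\le D+1$, let $\hat\lambda_j$ be the largest level $\ell$ that is unstable or satisfies $\lambda_j(\hat M_\ell)>\ell+\eta$. Set $\hat\lambda_j=0$ if there is none.
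4. Return $\hat d=\#\{j\le D:\hat\lambda_j>\hat\lambda_{D+1}+5\delta\}$.

The algorithm uses a bounded number of matrix products and eigendecompositions.

### 4.3 Dimension selection guarantees

**Theorem 4.2.** Given $q,L,D,\delta$, there are constants $m,\eta,\varepsilon,n_0$ such that the following holds under (A1)–(A2) for $n\ge n_0$. With probability at least $1-n^{-a}$, where $a=a(q)>0$:

(a) For every $j\le D+1$,
$$
-4\delta\le\hat\lambda_j-\max(\lambda_j,\ell_c)\le\delta .
$$
In particular, $\hat\lambda_{D+1}$ estimates $\ell_c$.

(b) The selected dimension satisfies
$$
\#\{j:\lambda_j>\ell_c+10\delta\}\le\hat d\le\#\{j:\lambda_j>\ell_c\}.
$$

(c) Suppose $1\le d\le D$ and $\lambda_d\ge\max(\lambda_{d+1},\ell_c)+4\delta$. Then every principal angle between $\mathcal U_{[d]}$ and the leading $d$-dimensional eigenspace of $\hat M_{\hat\lambda_d}$ has squared cosine at least $\eta/(2L^2)$.

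The upper bound in (b) controls overselection uniformly over the class, with no separation condition.

### 4.4 Optimality at every distribution

**Theorem 4.3.** Let $P=P_n\in\mathcal P_n(q,L)$ be any sequence of laws, and fix $D$ and $\delta\in(0,1)$. There are priors $\Pi_n$ on laws $Q$ such that, uniformly for $Q$ drawn from $\Pi_n$:

(a) $C^{-1}\le dQ/dP\le C$;

(b) $\|\Sigma_Q-\Sigma\|_F\le\log n$, and $\sup_{\|B\|_F\le1}\|\mathcal S_Q(B)-\mathcal S_P(B)\|_F=o(1)$;

(c) $\lambda_j(\Sigma_Q)\ge\min(\lambda_{j-1},\ell_c)-\delta$ for all $j\le D+1$, where $\lambda_0=\infty$.

Moreover, $P^{\otimes n}$ is contiguous with respect to the mixture. That is, for any events $A_n$,
$$
\int Q^{\otimes n}(A_n)\,\Pi_n(dQ)\to0\quad\Longrightarrow\quad P^{\otimes n}(A_n)\to0 .
$$

Here $\Sigma$, $\lambda_j$ and $\ell_c$ refer to $P$. Part (c) inserts an additional eigenvalue at height at least $\ell_c-\delta$. Parts (a) and (b) say that the alternatives keep bounded moments, the bulk spectrum and the fourth-moment operator. Any test whose power against them tends to one also rejects $P$ with probability tending to one.

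**Corollary 4.4 (The exact threshold).** Fix $D$ and $j\le D+1$.

(a) There is an estimator, not depending on $q$ or $L$, such that $\hat\lambda_j=\max(\lambda_j,\ell_c)+o_{\mathbb P}(1)$ uniformly on every class $\mathcal P_n(q,L)$.

(b) Let $\bar\lambda$ be any statistic with $\bar\lambda\ge\lambda_j-o_{\mathbb P}(1)$ uniformly on every such class. Then $\bar\lambda\ge\max(\lambda_j,\ell_c)-o_{\mathbb P}(1)$ along every sequence $P_n\in\mathcal P_n(q,L)$ with $\lambda_{j-1}\ge\ell_c$.

**Remark 4.1.** The lower bound concerns procedures that are valid throughout the moment classes. Structural knowledge about the alternatives, such as ellipticity or independent non-Gaussian entries, can permit a lower threshold; see [22] for the latter effect. Our alternatives need not preserve such structure.

## 5 Conclusion

With $4+\epsilon$ marginal moments, the second and fourth moments of a distribution determine exactly which principal components can be detected. One procedure attains this threshold without knowing the distribution.

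Our tuning constants are chosen for the proofs, and we have not studied numerical performance. We also leave open the case $q=4$, the critical window, a growing reference dimension, and the best possible subspace alignment.

## Appendix A: Proofs for Section 2

**Proof of Proposition 2.1.** Part (a) is Cauchy–Schwarz applied to $\mathbb E[(x^\top Bx)\langle x,e\rangle^2]$.

Since $|x^\top Bx|\le x^\top|B|x$, the supremum defining $\rho$ is attained at some $B\succeq0$. This maximizer is an eigenvector of $\mathcal S_x$, so (a) bounds its operator norm. The inequality $1\le p\|B\|^2$ completes (b).

The same matrix has $\operatorname{tr}B\ge1/\|B\|\ge\sqrt{\rho n}/L^2$. The spectral theorem gives
$$
\rho^m(\operatorname{tr}B)^2\le\langle I,\mathcal S_x^m(I)\rangle\le p\rho^m,
$$
which proves (c).

For (d), put $C_\phi=\mathbb E[\phi(x)xx^\top]$. If $\mathbb E\phi^2\le1$, then $\|C_\phi\|\le L^2$. By duality,
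$$
\rho(x;G)=\frac1n\sup_{\mathbb E\phi^2\le1}\operatorname{tr}(GC_\phi GC_\phi).
$$
All assertions follow by changing the two factors $G$ one at a time. ∎

## Appendix B: Proofs for Section 3

We use Burkholder's inequality in the following form. For $s\ge2$, a martingale starting at zero with differences $d_k$ satisfies
$$
\big\|\max_k|M_k|\big\|_{L^s}\le C_s\Big(\sum_k\|d_k\|_{L^s}^2\Big)^{1/2}.\tag{2}
$$
Fix $\beta=\beta(q)>0$ such that
$$
(1/2-7\beta)\,q/2>1+\beta .\tag{3}
$$
This is possible because $q>4$.

**Proof of Theorem 3.1.** Throughout, $n$ is sufficiently large. Write $\mathcal S=\mathcal S_x$, $\rho_1=1-\kappa/2$ and $\rho_2=1-\kappa/4$. By Proposition 2.1(a), the matrix $A=\sum_{j\ge0}\rho_1^{-j}\mathcal S^j(I)$ satisfies
$$
I\preceq A\preceq C(L,\kappa)I,\qquad \mathcal S(A)=\rho_1(A-I).\tag{4}
$$
For a constant $C_1$ chosen below, put
$$
b_k=\frac1{\rho_2-\rho_1k/n},\qquad\epsilon_k=n^{-4\beta}\exp(C_1k/n),\qquad E_k=\frac{1+2\tau\epsilon_k}{n}\Sigma .
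$$
Then $1\le b_k\le4/\kappa$ and $b_{k+1}/b_k\ge1+\rho_1b_k/n$.

*Step 1: a censored resolvent.* Start from $G_0=I$. Given $G_k\succ0$, let $F_k=(G_k^{-1}+E_k)^{-1}$. The resolvent identity gives
$$
G_k=F_k+F_kE_kF_k+F_kE_kG_kE_kF_k.\tag{5}
$$
Call a vector $y$ *good at time $k$* if
$$
|y^\top(F_k-I)y|\le\epsilon_k\|y\|^2,\qquad y^\top F_kAF_ky\le b_k\,y^\top Ay .
$$
Both conditions are invariant under scaling of $y$. Define
$$
\alpha_k=\frac{\mathbf 1\{x_{k+1}\text{ is good at time }k\}}{n-x_{k+1}^\top(F_k-I)x_{k+1}},\qquad v_k=\sqrt{\alpha_k}\,F_kx_{k+1},\qquad G_{k+1}=F_k+v_kv_k^\top,
$$
where $\alpha_k=0$ if the observation is not good.

For a good observation, $|n\alpha_k-1|\le2\tau\epsilon_k$, and the Sherman–Morrison formula gives
$$
G_{k+1}^{-1}=G_k^{-1}+E_k-\frac{x_{k+1}x_{k+1}^\top}{n+\|x_{k+1}\|^2}.\tag{6}
$$
In all cases, $G_{k+1}\succ0$ and $\|v_k\|\le C$.

Let $\mathbb E_k$ denote expectation given $x_1,\dots,x_k$. Let $\pi_k$ be the conditional probability that a fresh observation is not good at time $k$. The matrix $\Delta_k=\mathbb E_k[\alpha_kx_{k+1}x_{k+1}^\top]-E_k$ satisfies
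$$
\Delta_k\preceq0,\qquad\|\Delta_k\|\le\frac Cn(\epsilon_k+\sqrt{\pi_k}).\tag{7}
$$
The second bound uses Cauchy–Schwarz, and its constant does not depend on $C_1$.

*Step 2: a rough norm bound.* Fix an integer $m\ge2$ and abbreviate $F=F_k$, $v=v_k$. In the expansion of $\operatorname{tr}(F+vv^\top)^m$, a term with $j\ge2$ factors $vv^\top$ equals $\prod_{i=1}^jv^\top F^{a_i}v$, where $\sum_i a_i=m-j$. Let $\mu$ be the spectral measure of $F$ at $v/\|v\|$. By Hölder's inequality, this term is at most
$$
\int\|v\|^{2j}t^{m-j}\,d\mu(t)\le\|v\|^2\,v^\top F^{m-2}v+\|v\|^{2m}.
$$
Its conditional expectation is therefore at most $C_m(n^{-1}\operatorname{tr}F^m+1)$.

By (7), the terms with one factor $vv^\top$ have total expectation at most $m\operatorname{tr}(F^{m+1}E_k)$. On the other hand, convexity and (5) give
$$
\operatorname{tr}G_k^m\ge\operatorname{tr}F^m+m\operatorname{tr}(F^{m+1}E_k).
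$$
Consequently,
$$
\mathbb E_k\operatorname{tr}G_{k+1}^m\le(1+C_m/n)\operatorname{tr}G_k^m+C_m .
$$
Thus $\mathbb E\operatorname{tr}G_k^m\le C_mn$. Taking $m>3/\beta$ yields
$$
\mathbb P\big(\max_{k\le n}\|G_k\|>n^\beta\big)\le1/n.\tag{8}
$$

*Step 3: every fixed direction stays good.* Let $T$ be the first $k$ at which $\|G_k\|>n^\beta$, or $\sum_{j\le k}\pi_j>1$, or $k=n$. Then $\|G_k\|\le2n^\beta$ for $k\le T$, and $\sum_{k<T}\sqrt{\pi_k}\le\sqrt n$.

Fix $e$ and put $f_k=e^\top G_ke$ and $h_k=e^\top G_kAG_ke$. For $k<T$, equations (5) and (7) give
$$
|\mathbb E_kf_{k+1}-f_k|\le\frac Cn(\epsilon_k+\sqrt{\pi_k})\|F_ke\|^2+Cn^{3\beta-2}.\tag{9}
$$
Writing $F=F_k$ and $x=x_{k+1}$, we also have
$$
\begin{aligned}
h_k&=e^\top FAFe+2e^\top FAFE_kFe+O(n^{4\beta-2}),\\
h_{k+1}&=e^\top FAFe+2\alpha_k\,e^\top FAFxx^\top Fe+\alpha_k^2\,(x^\top FAFx)\langle x,Fe\rangle^2 .
\end{aligned}
$$
By goodness, the last term has conditional expectation at most $(1+2\tau\epsilon_k)^2b_k\,e^\top F\mathcal S(A)Fe/n$. Now (4) and (7) imply
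$$
\mathbb E_k\frac{h_{k+1}}{b_{k+1}}\le\frac{h_k}{b_k}+Cn^{3\beta-1}(\epsilon_k+\sqrt{\pi_k}).\tag{10}
$$
The error terms in (10) sum to $o(1)$ over $k<T$.

For $k<T$, the random parts of $f_{k+1}$ and $h_{k+1}$ are bounded by sums of terms $Cn^{-1}|\langle x,y\rangle\langle x,y'\rangle|$. Here $y,y'$ depend only on the past and satisfy $\|y\|\|y'\|\le Cn^{3\beta}$. Hence the martingale differences of $f_k$ and $h_k/b_k$, stopped at $T$, have $L^{q/2}$ norm at most $Cn^{3\beta-1}$. By (2) and (3), both martingales stay within $\epsilon_0/4$ of zero outside an event of probability at most $n^{-1-\beta}$.

Outside that event, (10) gives $h_k\le b_k(\rho_2\,e^\top Ae+o(1))$ for all $k\le T$. Replacing $G_k$ by $F_k$ changes $f_k$ and $h_k$ by $O(n^{3\beta-1})$. Thus $e$ satisfies the second goodness condition, and $\|F_ke\|^2\le4\|A\|/\kappa$.

Insert this bound in (9) and use $n^{-1}\sum_{j<k}\epsilon_j\le\epsilon_k/C_1$. We obtain
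$$
|f_k-1|\le\epsilon_0/4+C_2\epsilon_k/C_1+O(n^{-1/2}),
$$
where $C_2$ does not depend on $C_1$. Choose $C_1=4C_2$. Then the first goodness condition holds as well, so
$$
\mathbb P(e\text{ fails to be good at some }k\le T)\le n^{-1-\beta}.\tag{11}
$$

*Step 4: removing the censoring.* Apply (11) to the direction of an independent copy of $x$. This gives
$$
\mathbb E\sum_{k\le T}\pi_k\le2n^{-\beta}.
$$
Combine this with (8) and Markov's inequality. With probability $1-O(n^{-\beta})$, we have $T=n$, every observation is good, and $\max_k\|G_k\|\le n^\beta$.

On this event, (6) gives $\|G_k^{-1}-H_k\|\le Cn^{-4\beta}$. Hence $H_k\succ0$ for all $k$, and $\|H_n^{-1}-G_n\|\le Cn^{-2\beta}$. The two assertions about $e$ follow from Step 3.

*Step 5: a constant gap.* For a small fixed $s>0$, consider
$$
y=\frac{(I+sA)^{1/2}x}{\sqrt{1-s\,x^\top Ax/n}} .
$$
By Proposition 2.1(d), this vector satisfies the hypotheses with $(2L,2\tau,\kappa/2)$ in place of $(L,\tau,\kappa)$. Moreover,
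$$
\frac{yy^\top}{n+\|y\|^2}=(I+sA)^{1/2}\frac{xx^\top}{n+\|x\|^2}(I+sA)^{1/2}.
$$
Apply the positivity proved in Step 4 to $y$, conjugate by $(I+sA)^{-1/2}$, and expand in $s$. This gives, for all $k$,
$$
0\preceq H_k-s\Big(A-\frac kn\mathcal S(A)\Big)+Cs^2I .
$$
By (4), $A-\mathcal S(A)\succeq I$. Therefore $H_k\succeq(s/2)I$ when $s$ is small enough. ∎

**Proof of Corollary 3.2.** Fix $\gamma'>\gamma$ and replace $x$ by $x\mathbf 1\{\|x\|^2\le\gamma'n\}$. With probability tending to one, this changes no observation. Since $(x^\top Bx)^2\le\|x\|^2x^\top B^2x$, we have $\rho(x)\le\gamma'$.

For $\theta>\sqrt{\gamma'}$, Theorem 3.1 applied to $x/\sqrt\theta$ gives
$$
\frac1{n(\theta+\gamma')}\sum_ix_ix_i^\top\preceq\sum_i\frac{x_ix_i^\top}{n\theta+\|x_i\|^2}\preceq(1+1/\theta)I .
$$
Let $\theta\downarrow\sqrt{\gamma'}$ and $\gamma'\downarrow\gamma$. ∎

## Appendix C: Proofs for Section 4

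**Proof of Proposition 4.1.** Part (a) follows from (2).

For (b), linear combinations are immediate. Summing over coordinates with Minkowski's inequality shows that every proxy satisfies $\mathbb E\|\hat Be\|^{q/2}\le C$. For a product, write
$$
\hat B_1\hat B_2-B_1B_2=(\hat B_1-B_1)\hat B_2+B_1(\hat B_2-B_2),
$$
and condition on $\hat B_2$ in the first term.

For (c), inequality (2) controls $\hat{\mathcal S}_J(B)-\mathcal S_{\tilde x}(B)$, because $|\tilde x^\top B\tilde x|/n\le C$. Conditioning on $\tilde x_i$ gives
$$
\big\|n^{-1}\tilde x_i^\top(\hat B-B)\tilde x_i\,\langle\tilde x_i,e\rangle\langle\tilde x_i,e'\rangle\big\|_{L^{q/2}}\le Cn^{-1/2}.
$$
Averaging over $i$ controls $\hat{\mathcal S}_J(\hat B-B)$. ∎

**Proof of Theorem 4.2.** We choose $m$ and $\eta$ first, then $\varepsilon$, and then $n_0$. The grid is finite, so it suffices to bound failure probabilities at each level $\ell$.

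Put $G=f_\ell(\Sigma)$, $\tilde\Sigma=\mathbb E\tilde x\tilde x^\top$ and $\tilde\rho=\rho(\tilde x;G)$. For small $\varepsilon$, the spectrum of $G$ lies in $[1/(2\Lambda),2/\delta]$.

*Step 1: the stability test.* Hölder's and Markov's inequalities give $\sup_e\mathbb E\langle x-\tilde x,e\rangle^4\to0$ as $\varepsilon\to0$, uniformly over the class. Hence $\|\tilde\Sigma-\Sigma\|\to0$. Since $\mathcal S_x=\mathcal S_{\tilde x}+\mathcal S_{x-\tilde x}$, Proposition 2.1(b) also gives $|\tilde\rho-\rho(x;G)|\to0$.

If $\ell\ge\lambda_{D+1}+\delta$, then $g_\ell(\Sigma)-R_\ell$ has rank at most $D$ and norm at most $1/\delta$. Proposition 2.1(d) then yields $|\tilde\rho-\rho(x;R_\ell)|\le\kappa$ for small $\varepsilon$ and large $n$. By (1),
$$
\begin{aligned}
\ell\ge\ell_c+\delta\ &\Longrightarrow\ \tilde\rho\le1-7\kappa,\\
\lambda_{D+1}+\delta\le\ell\le\ell_c\ &\Longrightarrow\ \tilde\rho\ge1-\kappa .
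\end{aligned}\tag{12}
$$

By Proposition 4.1, $\hat B_m$ is a proxy for $B_m=G^{1/2}\mathcal S_{G^{1/2}\tilde x}^m(I)G^{1/2}$. Thus $n^{-1}\operatorname{tr}(\hat B_m-B_m)$ is $O(n^{-1/2})$ in $L^2$. Proposition 2.1(c) gives
$$
c\tilde\rho^{\,m+1}\le n^{-1}\operatorname{tr}B_m\le C\tilde\rho^{\,m},
$$
where $c,C$ depend only on $L,\delta$. Choose $m$ large. With probability $1-O(1/n)$, the level is declared unstable if $\tilde\rho\ge1-\kappa$, and is not declared unstable if $\tilde\rho\le1-7\kappa$.

*Step 2: the weighted matrix.* Suppose $\tilde\rho<1-\kappa$. Define
$$
M=\sum_{i\le n'}\frac{\tilde x_i\tilde x_i^\top}{n'+\tilde x_i^\top G\tilde x_i},\qquad K=G^{-1}+\tilde\Sigma-M .
$$
For $\varepsilon\le\kappa/2$, Theorem 3.1 applies to $G^{1/2}\tilde x$ with sample size $n'$ and margin $\kappa/2$. Its final matrix is $G^{1/2}KG^{1/2}$. Apply the theorem to finitely many vectors and polarize. We obtain $K\succ0$ and, uniformly over unit vectors $u\in\mathcal U_{[D+1]}$,
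$$
u^\top K^{-1}u=u^\top Gu+o(1),\qquad\|K^{-1}u\|^2\le C_3 .\tag{13}
$$
The constant $C_3$ depends only on $L,D,\delta$, because $C_0$ does not depend on $\tau$. Set $\eta=1/(4\delta C_3)$.

The proxy $\hat G_0$ is independent of the main sample. By (3) and a union bound, $\max_i|\tilde x_i^\top(\hat G_0-G)\tilde x_i|\le n^{1-\beta}$ with probability at least $1-n^{-\beta}$. The weights in $\hat M_\ell$ and $M$ then agree up to a uniform factor $1+o(1)$. Since $K\succ0$ bounds $\|M\|$, we get $\|\hat M_\ell-M\|=o(1)$.

Finally, $1/g_\ell(t)+t=\ell+(t+\delta-\ell)_+$. For small $\varepsilon$, therefore,
$$
\hat M_\ell=\ell I+\Theta-K+E,\qquad\Theta=(\Sigma+(\delta-\ell)I)_+,\qquad\|E\|\le\eta/2.\tag{14}
$$

*Step 3: counting eigenvalues.* Continue to assume $\tilde\rho<1-\kappa$, and let $j\le D+1$. If $\ell\ge\lambda_j+\delta$, then $\Theta$ has rank less than $j$. Hence (14) gives $\lambda_j(\hat M_\ell)\le\ell+\eta/2$.

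If $\ell\le\lambda_j-\delta$, take a unit vector $u\in\mathcal U_{[j]}$, and put $w=K^{-1}u$ and $s=u^\top K^{-1}u$. Then $\Theta\succeq2\delta uu^\top$. Also, (13) gives $s\ge0.9/\delta$ for small $\varepsilon$. Thus
$$
w^\top(\Theta-K)w\ge2\delta s^2-s\ge\frac1{2\delta}\ge2\eta\|w\|^2 .
$$
This holds on the $j$-dimensional space $K^{-1}\mathcal U_{[j]}$, so $\lambda_j(\hat M_\ell)>\ell+\eta$.

*Step 4: conclusion.* By (12) and Step 3, no level $\ell\ge\max(\lambda_j,\ell_c)+\delta$ qualifies in the definition of $\hat\lambda_j$. Every level $\ell\le\lambda_j-\delta$ qualifies, either by instability or by Step 3. Hence $\hat\lambda_j\ge\lambda_j-2\delta$.

If $\ell_c\ge\lambda_{D+1}+2\delta$, then (12) provides an unstable level in $[\ell_c-\delta,\ell_c]$. Otherwise, $\hat\lambda_j\ge\lambda_{D+1}-2\delta\ge\ell_c-4\delta$. This proves (a), and (b) follows from (a).

For (c), put $\ell=\hat\lambda_d\ge\lambda_d-2\delta$. This level is not unstable, so $\lambda_d(\hat M_\ell)>\ell+\eta$. Moreover, $\Theta$ is supported on $\mathcal U_{[d]}$ and has norm at most $L^2$. By (14), every unit vector $v$ in the leading $d$-dimensional eigenspace of $\hat M_\ell$ satisfies $v^\top\Theta v\ge\eta/2$. The claim follows. ∎

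**Proof of Theorem 4.3.** For those $n$ with $\ell_c<\lambda_{D+1}+\delta$, take $Q=P$. We may therefore assume $\ell_c\ge\lambda_{D+1}+\delta$, so that $\rho(x;R_{\ell_c})=1$.

Put $\epsilon=\delta/(4\Lambda)$ and $G=(1-\epsilon)R_{\ell_c}$. For a constant $\tau$ chosen next, let
$$
z=n^{-1/2}G^{1/2}x\,\mathbf 1\{x^\top Gx\le\tau n\},\qquad r=\|z\|^2 .
$$
The moment assumption gives
$$
\|\langle z,e\rangle\|_{L^4}+\|\langle z,z'\rangle\|_{L^4}\le Cn^{-1/2},\qquad\|\langle x,x'\rangle\|_{L^q}\le Cn^{1/2}.\tag{15}
$$

Let $B$ be the matrix of Proposition 2.1(b) for $G^{1/2}x$. Its eigenvalue is $(1-\epsilon)^2$, its range lies in that of $G$, and $\|B\|\le Cn^{-1/2}$. The variables $n^{-1}(x^\top G^{1/2}BG^{1/2}x)^2$ are bounded by $C(x^\top Gx/n)^2$, which is uniformly integrable because $q>4$. We can thus fix $\tau$ so that
$$
n\,\mathbb E(z^\top Bz)^2\ge(1-\epsilon)^3.\tag{16}
$$

*Step 1: the alternatives.* Let $\zeta$ be a smooth, even, compactly supported function that equals one on $[-1,1]$ and is nonincreasing on $[0,\infty)$. For a large constant $K$, put
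$$
\psi(t)=\int_0^ts\,\zeta(s/K)\,ds .
$$
This function is even and bounded, equals $t^2/2$ on $[-K,K]$, and satisfies $0\le\psi\le t^2/2$ and $\psi''\le1$.

Let $\omega\sim\mathcal N(0,I_p)$, and define
$$
\varphi_r(t)=c_r\exp\frac{\psi(t)}{1+r},\qquad\phi_x(\omega)=\varphi_r(\langle\omega,z\rangle),
$$
where $c_r$ is chosen so that $\mathbb E_\omega\phi_x=1$. Uniformly in $r\le\tau$, the function $\varphi_r$ is bounded above and away from zero, and its derivatives are bounded. Set
$$
N(\omega)=\mathbb E_x\phi_x(\omega),\qquad Q_\omega(dx)=\frac{\phi_x(\omega)}{N(\omega)}P(dx).
$$
Property (a) is immediate.

Let $s(r)=\mathbb E\varphi_r''(\sqrt r\,\xi)$ with $\xi\sim\mathcal N(0,1)$. If $\psi(t)$ were $t^2/2$, the tilted Gaussian would have variance $r(1+r)$. In that case $s(r)$ would equal $1/(1+r)+r/(1+r)=1$. By dominated convergence,
$$
\sup_{r\le\tau}|s(r)-1|\to0\quad\text{as }K\to\infty.\tag{17}
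$$
We take $K$ large enough that $s(r)\ge1-\epsilon$.

Finally, we separate the quadratic part of $N$ by writing
$$
W=\mathbb E_\omega\nabla^2N=\mathbb E[s(r)zz^\top],\qquad\chi(\omega)=\tfrac12(\omega^\top W\omega-\operatorname{tr}W),\qquad\Delta=N-1-\chi .
$$

*Step 2: a log-concave substitute for the posterior.* Let observations from $P$ arrive at the times $t_i$ of a unit-rate Poisson process, up to time $t_*=n+n^{2/3}$. Define
$$
Z_t=\mathbb E_\omega\Big[\exp(-t\chi)\prod_{t_i\le t}\phi_{x_i}\Big],\qquad
\nu_t(F)=\frac1{Z_t}\,\mathbb E_\omega\Big[F\exp(-t\chi)\prod_{t_i\le t}\phi_{x_i}\Big].
$$
The probability measure $\nu_t$ is even. Since $\psi''\le1$, the Hessian of its negative log-density is everywhere at least
$$
\mathsf H_t=I+tW-\sum_{t_i\le t}\frac{z_iz_i^\top}{1+\|z_i\|^2}.
$$

Apply Theorem 3.1 to $\sqrt{\bar n}\,z$ with sample size $\bar n=\lceil n+2n^{2/3}\rceil$. Its parameter $\rho$ is at most $(1-\epsilon)^2\bar n/n$, so the hypothesis holds. The resulting gap $c$ does not depend on $K$.

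With probability tending to one, the number of arrivals by time $t$ differs from $t$ by at most $n^{2/3}$ for all $t\le t_*$. Also, $n\|W-\mathbb Ezz^\top\|\le C\sup_r|s(r)-1|$. By (17), we may fix $K$ so that the stopping time
$$
T=\inf\{t:\mathsf H_t\not\succeq(c/2)I\}
$$
satisfies $\mathbb P(T>t_*)\to1$.

For $t<T$, the Brascamp–Lieb inequality [8] states that $\operatorname{Var}_{\nu_t}F\le(2/c)\,\nu_t(\|\nabla F\|^2)$. If $F$ is even, its gradient has mean zero. Applying the inequality twice therefore gives
$$
\operatorname{Var}_{\nu_t}F\le C\nu_t(\|\nabla^2F\|_F^2)\qquad(F\text{ even}).\tag{18}
$$

Regard $\mathcal C_t(x,x')=\operatorname{Cov}_{\nu_t}(\phi_x,\phi_{x'})$ as an operator on $L^2(P)$. Apply (18) to $F=\mathbb E_x[h(x)\phi_x]$ for arbitrary $h\in L^2(P)$. This shows that $0\preceq\mathcal C_t\preceq C\mathcal C_t'$, where
$$
\mathcal C_t'(x,x')=\nu_t\big(\varphi_r''(\langle\omega,z\rangle)\,\varphi_{r'}''(\langle\omega,z'\rangle)\big)\langle z,z'\rangle^2 .
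$$
The Hilbert–Schmidt norm is monotone on nonnegative operators. Hence (15) gives
$$
\|\mathcal C_t\|_F\le C/n\qquad(t<T).\tag{19}
$$

*Step 3: evolution of the measure.* Consider the functions of $\omega$
$$
F_1=\sqrt n\,(\phi_\cdot-1),\qquad F_2=n(\nabla^2N-W),\qquad F_3=n\Delta .
$$
They take values in $L^2(P)$, in the symmetric matrices, and in $\mathbb R$, respectively. All three are even and have mean zero under $\nu_0$. Put
$$
A_t=1+\|\nu_t(F_1)\|_{L^2(P)}+\|\nu_t(F_2)\|_F ,
$$
and let $V_t(F)$ be the Hilbert–Schmidt norm of the covariance operator of $F$ under $\nu_t$.

By (15), $\|\nabla^4N\|_F^2\le C\,\mathbb E\langle z,z'\rangle^4\le Cn^{-2}$. So (18), applied entrywise, bounds the total variance of $F_2$ by $C$. Using also (19) and the identity $\nabla^2F_3=F_2$, we obtain
$$
V_t(F_1)+V_t(F_2)\le C,\qquad V_t(F_3)\le CA_t^2\qquad(t<T).\tag{20}
$$

Write $m_t(x)=\nu_t(\phi_x)$. This is bounded above and away from zero, and $\|m_t-1\|_{L^2(P)}\le A_t/\sqrt n$. Between arrivals, $\nu_t(F)$ has derivative $-\operatorname{Cov}(F,\chi)$. An arrival at $x$ changes it by $\operatorname{Cov}(F,\phi_x)/m_t(x)$, evaluated just before the jump. Thus $\nu_t(F)$ is the sum of a martingale and a drift with rate
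$$
\operatorname{Cov}_{\nu_t}(F,Y_t),\qquad Y_t=\Delta+\mathbb E_x\big[(m_t(x)^{-1}-1)\phi_x\big].
$$

By (19) and (20), the standard deviation of $Y_t$ is at most $CA_t/n$. The drift rate therefore has norm at most $C\sqrt{V_t(F)}\,A_t/n$. The predictable quadratic variation of the martingale has rate at most
$$
C\,\mathbb E_x\|\operatorname{Cov}(F,\phi_x)\|^2\le CV_t(F)\|\mathcal C_t\|_F\le CV_t(F)/n .
$$
The first inequality is Cauchy–Schwarz with two independent draws from $\nu_t$.

For $F_1$ and $F_2$, these bounds give, for $t\le t_*$,
$$
\mathbb EA_{t\wedge T}^2\le C+\frac Cn\int_0^t\mathbb EA_{s\wedge T}^2\,ds .
$$
Gronwall's inequality yields $\mathbb EA_{t\wedge T}^2\le C$. The same bounds applied to $F_3$ then give $\mathbb E|\nu_{t\wedge T}(F_3)|\le C$.

Finally, $\log Z_t$ has jumps $\log m_t(x)$ and derivative $-\nu_t(\chi)$ between jumps. Its drift rate is
$$
\mathbb E_x[\log m_t-m_t+1]+\nu_t(\Delta),
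$$
which has absolute value at most $C(A_t^2+|\nu_t(F_3)|)/n$. Its predictable quadratic variation has rate at most $CA_t^2/n$. Since $\mathbb P(T>t_*)\to1$, we conclude that
$$
\log Z_{t_*}=O_{\mathbb P}(1),\qquad t_*\nu_{t_*}(\Delta)=O_{\mathbb P}(1).\tag{21}
$$

*Step 4: contiguity.* Replace the intensity $dt\,P(dx)$ by $dt\,\phi_x(\omega)P(dx)$, and average over $\omega$. The likelihood ratio of the resulting mixture is
$$
\mathbb E_\omega\Big[\exp(-t_*(N-1))\prod_{t_i\le t_*}\phi_{x_i}\Big]
=Z_{t_*}\,\nu_{t_*}\big(\exp(-t_*\Delta)\big).
$$
By Jensen's inequality and (21), this is bounded away from zero in probability under the null. The null process is therefore contiguous with respect to the mixture.

Equation (19) at $t=0$ gives $N=1+O_{\mathbb P}(n^{-1/2})$. Both processes thus have at least $n$ arrivals with probability tending to one. Their first $n$ marks have laws $P^{\otimes n}$ and $\mathbb E_\omega Q_\omega^{\otimes n}$, so contiguity passes to these laws.

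*Step 5: the planted eigenvalue.* Write $\Sigma_{Q_\omega}=(\Sigma+\Xi)/N$, where $\Xi=\mathbb E_x[(\phi_x-1)xx^\top]$. By (15), (19) and Hölder's inequality,
$$
\begin{aligned}
\mathbb E_\omega\|\Xi\|_F^2&=\mathbb E[\mathcal C_0(x,x')\langle x,x'\rangle^2]\le C,\\
\mathbb E_\omega\|\Xi e\|^2&=\mathbb E[\mathcal C_0(x,x')\langle x,x'\rangle\langle x,e\rangle\langle x',e\rangle]\le Cn^{-1/2}.
\end{aligned}\tag{22}
$$
Likewise,
$$
\mathbb E_\omega\|N\mathcal S_{Q_\omega}-\mathcal S_P\|_F^2=n^{-2}\,\mathbb E[\mathcal C_0(x,x')\langle x,x'\rangle^4]\to0 .
$$
Indeed, $\mathcal C_0$ is bounded and tends to zero in $L^2$, while $n^{-2}\langle x,x'\rangle^4$ is bounded in $L^{q/4}$. Together with the bound on $N-1$, these estimates show that (b) holds with probability tending to one.

Put $v=G^{1/2}B\omega$, which is orthogonal to $\mathcal U_{[D]}$. Since $\|B\|_F=1$ and $\|B\|\to0$,
$$
v^\top(\ell_cI-\Sigma)v=(1-\epsilon)\|B\omega\|^2=1-\epsilon+o_{\mathbb P}(1).\tag{23}
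$$
Two Gaussian integrations by parts, followed by (16), give
$$
\mathbb E_\omega v^\top\Xi v=n\,\mathbb E[s(r)(z^\top Bz)^2]\ge(1-\epsilon)^4 .
$$
The gradient of $\omega\mapsto v^\top\Xi v$ has norm at most $Cn^{-1/2}(\|B\omega\|+\|B\omega\|^2)$. By the Gaussian Poincaré inequality, $v^\top\Xi v$ has variance $O(1/n)$. Consequently,
$$
v^\top(\Sigma+\Xi-\ell_cI)v\ge-3\epsilon(1-\epsilon)-o_{\mathbb P}(1).
$$
Equation (23) also gives $\ell_c\|v\|^2\ge1-\epsilon-o_{\mathbb P}(1)$. The Rayleigh quotient of $\Sigma_{Q_\omega}$ at $v$ is therefore at least $(1-3\epsilon)\ell_c-o_{\mathbb P}(1)$.

By (22), the compression of $\Sigma_{Q_\omega}$ to the orthonormal vectors $u_1,\dots,u_{j-1},v/\|v\|$ is diagonal up to $o_{\mathbb P}(1)$. Its first $j-1$ diagonal entries are $\lambda_i+o_{\mathbb P}(1)$. Since $3\epsilon\ell_c\le3\delta/4$, the minimax principle gives (c) with probability tending to one.

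Let $\Pi_n$ be the law of $Q_\omega$ conditioned on (b) and (c). This conditioning changes the mixture by $o(1)$ in total variation, so contiguity is preserved. ∎

**Proof of Corollary 4.4.** For (a), apply Theorem 4.2 with $(q,L,\delta)=(4+1/k_n,k_n,1/k_n)$, where $k_n\to\infty$ sufficiently slowly. Every fixed class is eventually contained in $\mathcal P_n(4+1/k_n,k_n)$.

For (b), fix $\delta$. The alternatives in Theorem 4.3 lie in a single class $\mathcal P_n(q,L')$ and satisfy $\lambda_j(\Sigma_Q)\ge\ell_c-\delta$. The event $\{\bar\lambda<\ell_c-2\delta\}$ therefore has vanishing probability under their mixture. By contiguity, it also has vanishing probability under $P_n^{\otimes n}$. Since $\delta$ is arbitrary and $\bar\lambda\ge\lambda_j-o_{\mathbb P}(1)$ by assumption, the claim follows. ∎
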